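\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarkn*}{Remark on Notation}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A Szeg\H{o} Theorem for Fourier Series of Arbitrary Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 42A65, 42A63; Secondary 30E20, 42C15, 60G25}
\begin{abstract}
We determine the Borel probability measures $\mu$ on the circle for which every $f\in L^p(\mu)$, $1\le p<\infty$, is the sum of a norm-convergent series $\sum_{n=0}^\infty c_nz^n$. The only obstruction is a localized Szeg\H{o} condition, in which the scales of the omitted arcs have finite Shannon entropy. When the obstruction is absent, the coefficients can be chosen linear in $f$. When it is present, no nontrivial series converges to zero. We also characterize the measures that have bi-infinite Fourier expansions with a Bessel sequence of coefficient functionals.
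\end{abstract}
\maketitle

\section{Introduction}

Let $m$ be normalized Lebesgue measure on the unit circle $\T$, and let $\mu=w\,m+\mu_s$ be a Borel probability measure with singular part $\mu_s$. A \emph{Fourier series} for $f\in L^p(\mu)$ is a series $\sum_{n=0}^\infty c_nz^n$ that converges to $f$ in norm. By the theorem of Szeg\H{o}, Kolmogorov and Kre\u{\i}n, the polynomials in $z$ are dense in $L^p(\mu)$ exactly when $\int\log w\,dm=-\infty$. The existence of Fourier series is a stronger property, since a partial sum must keep all the coefficients of its predecessors.

Herr and Weber \cite{HW17}, building on the study of the Kaczmarz algorithm by Kwapie\'n and Mycielski \cite{KM01}, proved that every $f\in L^2(\mu)$ has a Fourier series when $\mu$ is singular. This also follows from work of Poltoratski\u{\i} \cite{Pol93}. Exponential frames cannot take the place of these series: de Dios Pont, Liehr and Taylor \cite{DLT26} recently showed that the ternary Cantor measure has none.

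When $\mu$ is not singular the Kaczmarz iteration no longer recovers every function, and Herr and Weber asked whether bi-infinite series are then available. Berner \cite{Ber24} and Berner and Weber \cite{BW24} gave examples, counterexamples and necessary conditions, and left a characterization open. In another direction, Grigorian \cite{Gri99} and Lev and Tselishchev \cite{LT23} constructed special weights for which non-unique expansions exist. We know of no earlier criterion that applies to a general measure.

In this paper we solve the one-sided problem for all measures and all $1\le p<\infty$ (Theorem \ref{main}). Many measures that are not singular turn out to have Fourier series. The criterion is independent of $p$, as Szeg\H{o}'s is, but it depends on $\mu_s$. We also solve the bi-infinite problem when the coefficient functionals form a Bessel sequence, as they do in \cite{HW17} (Theorem \ref{two}). We do not characterize bi-infinite expansions with unrestricted coefficients.

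The closest methods are those of Khrushchev \cite{Khr78} and of Bergqvist and Malman \cite{BM24}, who determined when polynomials can tend to $1$ in a weighted Bergman space and to $0$ in $L^p(w\,m)$. For the standard weights, the condition is that $\int_R\log w\,dm=-\infty$ for every Beurling--Carleson set $R$ of positive measure. We borrow their general plan: harmonic measure on a subdomain in one direction, and an outer function built from a distribution of mass in the other. In our problem, however, sharp partial sums must be controlled, and no Bergman weight is given in advance. Duality produces an arbitrary summable sequence of weights, and this leads to a different entropy.

\subsection{Szeg\H{o} Families}
Write $|A|=m(A)$ and $\log^-t=\max(0,-\log t)$. The Poisson and Cauchy integrals of a measure $\nu$ are
\[
P\nu(z)=\int P(z,\zeta)\,d\nu(\zeta),\quad P(z,\zeta)=\frac{1-|z|^2}{|\zeta-z|^2},\qquad K\nu(z)=\int\frac{d\nu(\zeta)}{1-\bar\zeta z}.
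\]
For an arc $I$ with center $\zeta_I$, let $z_I=(1-|I|)\zeta_I$. The \emph{generation} of $I$ is the integer $k\ge0$ with $2^{-k-1}<|I|\le2^{-k}$.

\begin{definition}
Let $\cI$ be a family of disjoint arcs, possibly empty. Let $R=\T\setminus\bigcup_{I\in\cI}I$, and let $\eps_k$ be the total length of the arcs of $\cI$ of generation $k$. We call $\cI$ a \emph{Szeg\H{o} family} for $\mu$ if $|R|>0$ and
\begin{gather}
\int_R\log^-w\,dm+\sum_{I\in\cI}|I|\log^-P\mu(z_I)<\infty,\label{S1}\\
\sum_{k=0}^\infty\eps_k\log\frac1{\eps_k}<\infty.\label{S2}
\end{gather}
\end{definition}

Condition \eqref{S1} is Szeg\H{o}'s condition after $\mu$ has been averaged at each arc of $\cI$. Condition \eqref{S2} says that the scale of the averaging has finite entropy. The empty family qualifies exactly when $\log w$ is integrable. The gaps of a closed set $R$ of positive measure qualify if $\log w$ is integrable on $R$ and $\sum|I|\log(1/|I|)<\infty$, which is the Beurling--Carleson condition. A singular measure has no Szeg\H{o} family.

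\subsection{The Normalized Cauchy Transform}
We write $S_NF$ for the $N$th partial sum of a power series $F$. The norms of $L^p(m)$ and $L^p(\mu)$ are $\|\cdot\|_p$ and $\|\cdot\|_{p,\mu}$.

For any probability measure $\lambda$ we have $\operatorname{Re}K\lambda=(1+P\lambda)/2$, so we may define
\[
V_\lambda f=\frac{K(f\lambda)}{K\lambda}=\sum_{n=0}^\infty c_nz^n .
\]
Comparing the coefficients of $z^N$ in $V_\lambda f\cdot K\lambda=K(f\lambda)$ shows that $f-S_NV_\lambda f$ is orthogonal to $z^N$ in $L^2(\lambda)$. Thus the sums $S_NV_\lambda f$ are the Kaczmarz iterates, as observed in \cite{HW17}, and by induction
\begin{equation}\label{kacz}
\|f-S_NV_\lambda f\|_{2,\lambda}^2=\|f\|_{2,\lambda}^2-\sum_{n=0}^N|c_n|^2 .
\end{equation}
In particular $V_\lambda$ is a contraction from $L^2(\lambda)$ to $H^2$. It is of weak type $(1,1)$ by Kolmogorov's theorem, because $|K\lambda|\ge1/2$. Marcinkiewicz interpolation gives the following result of \cite{Ale89}.

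\begin{theorem*}[Aleksandrov]
For $1<q\le2$ we have $\|V_\lambda f\|_{H^q}\le C_q\|f\|_{q,\lambda}$, where $C_q$ does not depend on the probability measure $\lambda$.
\end{theorem*}

\section{Main Results}

\begin{theorem}\label{main}
Let $\mu$ be a Borel probability measure on $\T$ and let $1\le p<\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] Every $f\in L^p(\mu)$ is the sum of a norm-convergent series $\sum_{n=0}^\infty c_nz^n$.
\item[(ii)] There are functions $g_n\in L^{p'}(\mu)$ such that every $f\in L^p(\mu)$ has the norm-convergent expansion
\[
f=\sum_{n=0}^\infty\Big(\int f\,\overline{g_n}\,d\mu\Big)z^n .
\]
\item[(iii)] Some series $\sum_{n=0}^\infty c_nz^n$, with coefficients not all zero, converges to $0$ in $L^p(\mu)$.
\item[(iv)] The measure $\mu$ has no Szeg\H{o} family.
\end{enumerate}
\end{theorem}

We need four lemmas. The first shows that a Szeg\H{o} family forces uniqueness, and the other three construct series when there is no such family. We will use two classical facts, found in \cite{Dur70} and \cite{GM05}.

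\begin{theorem*}[F. and M. Riesz]
\textup{(a)} A nonzero complex measure on $\T$ that annihilates $z^n$ for all $n\ge0$ has the form $H\,m$ with $\log|H|\in L^1(m)$.
\textup{(b)} On a rectifiable Jordan curve, harmonic measure and arc length have the same null sets.
\end{theorem*}

\begin{lemma}\label{unique}
If $\mu$ has a Szeg\H{o} family and $\sum_{n=0}^\infty c_nz^n$ converges to $0$ in $L^1(\mu)$, then every $c_n$ is zero.
\end{lemma}

\begin{proof}
Suppose not. Dividing by the first nonzero term, we may assume $c_0=1$. Let $Y$ be any partial sum of the series. Then $Y(0)=1$ and $\|S_NY\|_{1,\mu}\le C$ for all $N$. No constant in this proof depends on $Y$.

After subdividing finitely many arcs and discarding endpoints, we may assume that the arcs of the Szeg\H{o} family $\cI$ are open and of length at most $1/8$. Let $\gamma_I$ be the hyperbolic geodesic joining the endpoints of $I$. Then $R\cup\bigcup\gamma_I$ is a rectifiable Jordan curve surrounding $0$. Let $\omega$ be its harmonic measure at $0$. We have $\omega(R)>0$ by the Riesz theorem, and $\omega\le m$ on $R$ by the maximum principle.

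For $\zeta\in\T$ and $0<t<1$, the positive harmonic function $P((1-t)z,\zeta)$ equals $1$ at $z=0$. It is at least $1/(4t)$ where $|z|\le1$ and $|z-\zeta|\le t$. Hence $\omega\{|z-\zeta|\le t\}\le4t$. On $\gamma_I$ the quantity $1-|z|$ is comparable to the distance from $z$ to the nearer endpoint of $I$. With $G_I(z)=\max(1,|I|/(1-|z|))$, it follows that
\begin{equation}\label{geod}
\int_{\gamma_I}(1+\log G_I)\,d\omega\le C|I| .
\end{equation}

Let $I\in\cI$ have generation $k$, and put
\[
d_I(\zeta)=\frac{|\zeta-z_I|}{|I|},\qquad T_k(\zeta)=2^{-k}\sum_{N=0}^\infty\frac{|S_NY(\zeta)|}{(1+N2^{-k})^2},\qquad A_I=\inf_{\zeta\in\T}d_I(\zeta)T_k(\zeta).
\]
Note that $\int T_k\,d\mu\le C$. For $z\in\D$ and $\zeta\in\T$, Abel summation gives
\[
Y(z)=(1-z\bar\zeta)\sum_{N=0}^\infty S_NY(\zeta)(z\bar\zeta)^N .
\]
For $z\in\gamma_I$ we have $|1-z\bar\zeta|\le C2^{-k}d_I(\zeta)$ and $|z|^N\le CG_I(z)^2(1+N2^{-k})^{-2}$. Therefore
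\begin{equation}\label{Ybound}
|Y|\le CA_IG_I^2\quad\text{on }\gamma_I .
\end{equation}

Let $\cI_k$ denote the arcs of $\cI$ of generation $k$. They are disjoint and of comparable lengths, so $\sum_{\cI_k}d_I^{-3/2}\le C$ on $\T$. Since $|I|P\mu(z_I)\le2\int d_I^{-2}\,d\mu$, we get
\[
\sum_{\cI_k}|I|P\mu(z_I)A_I^{1/2}\le2\int\sum_{\cI_k}d_I^{-3/2}\,T_k^{1/2}\,d\mu\le C .
\]
Now $\frac12\log^+A_I\le\log(1+P\mu(z_I)A_I^{1/2})+\log^-P\mu(z_I)$, and Jensen's inequality yields
\[
\frac12\sum_{\cI_k}|I|\log^+A_I\le\eps_k\log\Big(1+\frac C{\eps_k}\Big)+\sum_{\cI_k}|I|\log^-P\mu(z_I).
\]
The right side is summable in $k$ by \eqref{S1} and \eqref{S2}. By \eqref{geod} and \eqref{Ybound}, the integral of $\log^+|Y|$ over $\bigcup\gamma_I$ against $\omega$ is bounded. Applying Jensen's inequality to $|Y|w$ on $R$, we obtain
\[
0=\log|Y(0)|\le\int\log|Y|\,d\omega\le C+\int_R\log^-w\,dm+\omega(R)\log\frac{\|Y\|_{1,\mu}}{\omega(R)} .
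\]
This is impossible, because $\|Y\|_{1,\mu}$ can be made arbitrarily small.
\end{proof}

\begin{remarkn*}
Let $\cD_k$ be the partition of $\T$ into $2^k$ half-open dyadic arcs, let $\E_k$ be the corresponding conditional expectation with respect to $m$, and let $r_k=1-2^{-k}$. If $\sigma$ is a dyadic stopping time, its \emph{stopping arcs} of generation $k$ are the arcs of $\cD_k$ on which $\sigma=k$. Put
\[
\rho=\min(1,P\mu)\ \text{ in }\D,\qquad \rho_k=\rho(z_I)\ \text{ on }I\in\cD_k,\qquad\rho_\infty=\min(1,w).
\]
By Fatou's theorem, $\rho_k\to\rho_\infty$ almost everywhere. For $I,I'\in\cD_k$, let $\kappa(I,I')$ be proportional to $(1+d)^{-2}$, where $d$ is the cyclic distance between their indices, and normalize so that $\sum_{I'}\kappa(I,I')=1$. The kernel $\kappa$ is symmetric, and $P(z,\zeta)\asymp2^k\kappa(I,I')$ for $z\in r_kI$ and $\zeta\in I'$.
\end{remarkn*}

Let $I\in\cD_k$ and $j\ge k\ge1$. By Harnack's inequality,
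\[
\int\rho_j\,P(z_I,\cdot)\,dm\le C\int\rho(r_j\zeta)P(z_I,\zeta)\,dm(\zeta)\le C\rho(r_jz_I)\le C\rho(z_I).
\]
The same bound holds for $j=\infty$ by bounded convergence. Consequently, with absolute constants,
\begin{equation}\label{super}
\E_k\rho_j\le C\rho_k\quad(k\le j\le\infty),\qquad\sum_{I'\in\cD_k}\kappa(I,I')\rho(z_{I'})\le C\rho(z_I).
\end{equation}

The next lemma controls sharp partial sums in $L^p(\mu)$ by integrals over circles inside the disc.

\begin{lemma}\label{partial}
Let $2\le p<\infty$, $0<t\le1$ and $O_t=1/(1-t+tK\mu)$. For $h$ analytic in $\D$ and $k\ge1$, put
\[
\cE_k(h)=\int_\T\big(2^{-kp}|h'|^p+|h|^p\rho\big)(r_k\zeta)\,dm(\zeta).
\]
Then for $2^{k-1}\le N<2^k$,
\[
\|S_N(O_th)\|_{p,\mu}^p\le C_p\,t^{-1}\cE_k(h)\qquad\text{and}\qquad\|S_NO_t\|_{p,\mu}\le C_p .
\]
\end{lemma}

\begin{proof}
Let $q=p'$, $\nu=t\mu$ and $\lambda=(1-t)m+\nu$. Then $O_t=1/K\lambda$ and $|O_t|\le2/(1+P\nu)$. Take $f$ with $\|f\|_{q,\nu}\le1$, and let $B=K(\zeta^Nf\nu)$ and $G=O_tB$. Since $\nu\le\lambda$, Aleksandrov's theorem gives $\|G\|_{H^q}\le C_q$.

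The integral $\int S_N(O_th)f\,d\nu$ is the $N$th Taylor coefficient of $O_thB=hG$. Cauchy's estimate for $(hG)'$ therefore gives
\begin{equation}\label{coef}
\Big|\int S_N(O_th)f\,d\nu\Big|\le C2^{-k}\int_\T\big(|h'G|+|hG'|\big)(r_k\zeta)\,dm(\zeta).
\end{equation}
We have $G'=O_t\,(B'-G\,(K\nu)')$. Moreover $(1-|z|)|(K\nu)'|\le P\nu$, and by H\"older's inequality
\[
(1-|z|)|B'|\le P(|f|\nu)\le(P\nu)^{1/p}\,P(|f|^q\nu)^{1/q}.
\]
Hence
\[
(1-|z|)|G'|\le2\min(1,P\nu)^{1/p}\big(P(|f|^q\nu)^{1/q}+|G|\big).
\]
The last factor has $L^q(m)$ norm at most $1+C_q$ on each circle $|z|=r$. Applying H\"older's inequality in \eqref{coef} and taking the supremum over $f$, we find
\[
t\,\|S_N(O_th)\|_{p,\mu}^p\le C_p\int_\T\big(2^{-kp}|h'|^p+|h|^p\min(1,tP\mu)\big)(r_k\zeta)\,dm(\zeta).
\]
This implies the first estimate. For $h=1$ the integral is at most $t$, which gives the second.
\end{proof}

The third lemma is where entropy enters. We solve an optimization problem by backward induction. If its value is too large, it defines a randomized stopping time, and fixing the random input produces a Szeg\H{o} family. This last device resembles the strong functional representation lemma of information theory \cite{LE18}.

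\begin{lemma}\label{mart}
Suppose that $\mu$ has no Szeg\H{o} family. Let $\Lambda>0$, and let $\delta_k>0$ satisfy
\begin{equation}\label{delta}
\sum_{k=0}^\infty\delta_k\le1,\qquad\delta_{k+1}\le\tfrac32\delta_k .
\end{equation}
For every sufficiently large $n$ there are a bounded stopping time $\sigma\ge n$ and a function $\psi\ge0$, constant on each stopping arc, with the following properties. If $\psi_k=\E_k\psi$, then everywhere on $\T$
\begin{equation}\label{psi}
\psi_n=\Lambda,\qquad\sum_{k\le\sigma}\delta_ke^{\psi_k/4}\le e^\Lambda+5,\qquad\rho_\sigma e^{\psi/4}\le3 .
\end{equation}
\end{lemma}

\begin{proof}
Let $t_n=\sum_{k\ge n}\delta_k$, and take $n\ge1$ so large that $8t_n\le e^{-\Lambda}$. We work separately on each $I_0\in\cD_n$. For $L>n$, define positive $\cD_k$-measurable functions $X_k$ on $I_0$ by $X_L=\rho_L$ and
\begin{equation}\label{rec}
X_k=\delta_k\rho_k+\exp(\E_k\log X_{k+1}),\qquad n\le k<L .
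\end{equation}
Since $X_k\le\delta_k\rho_k+\E_kX_{k+1}$, \eqref{super} gives $X_k\le C_0\rho_k$ with an absolute constant $C_0$. For any positive solution of \eqref{rec}, we write
\[
\pi_k=\frac{\delta_k\rho_k}{X_k}\in(0,1),\qquad\Pi_k=\prod_{j=n}^k(1-\pi_j),\qquad\Pi_{n-1}=1 .
\]
Then
\begin{equation}\label{drift}
\E_k\log X_{k+1}=\log X_k+\log(1-\pi_k),\qquad\Pi_{k-1}-\Pi_k=\pi_k\Pi_{k-1}.
\end{equation}

\smallskip
\emph{Step 1: $X_n\le8t_n$ for some $L$.} Suppose not. Letting $L\to\infty$ along a diagonal subsequence, we obtain a solution of \eqref{rec} for all $k\ge n$, with $\delta_k\rho_k\le X_k\le C_0\rho_k$ and $X_n\ge8t_n$.

Give $I_0$ normalized Lebesgue measure, and let $U_n,U_{n+1},\dots$ be uniform random variables on $(0,1)$, independent of each other and of the point of $I_0$. Write $\mathbf E$ for expectation on the product space. Let $\tau$ be the first $k\ge n$ with $U_k\le\pi_k$, and let $\tau=\infty$ if there is none. Given the point of $I_0$, the probability that $\tau>k$ is $\Pi_k$. By \eqref{drift} and the inequality $(1-x)\log(1-x)\ge-x$,
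\[
\mathbf E\log X_{\tau\wedge(k+1)}-\mathbf E\log X_{\tau\wedge k}=\mathbf E[\Pi_k\log(1-\pi_k)]\ge-\mathbf E[\Pi_{k-1}-\Pi_k].
\]
Summing gives $\mathbf E\log X_{\tau\wedge k}\ge\log X_n-1$. Let $X_*=X_\tau$ if $\tau<\infty$, and $X_*=C_0\rho_\infty$ otherwise. Then $\limsup_kX_{\tau\wedge k}\le X_*\le C_0$ almost surely. The $X_k$ are uniformly bounded, so Fatou's lemma gives
\begin{equation}\label{logX}
\mathbf E\log X_*\ge\log(8t_n)-1 .
\end{equation}
On the event $\tau=k$ we have
\begin{equation}\label{stopped}
X_*=\delta_k\rho_k/\pi_k\le\delta_k/U_k\qquad\text{and}\qquad X_*\le C_0\rho_k .
\end{equation}

The variable $Z=\sup_{k\ge n}\delta_k/U_k$ exceeds $xt_n$ with probability at most $1/x$. Hence $\mathbf E\log Z\le\log t_n+1$. If $\tau$ were almost surely finite, \eqref{logX} and \eqref{stopped} would give $\log8\le2$, which is false. So $\tau=\infty$ with positive probability.

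Put $\beta_k=\min(1,\delta_k/U_k)^2$, so that $\mathbf E\beta_k\le2\delta_k$. By Fubini's theorem we can fix the values of all the $U_k$ in such a way that
\[
\sum_k\beta_k<\infty,\qquad\int_{I_0}\log^-X_*\,dm<\infty,\qquad|\{\tau=\infty\}|>0 .
\]
Now $\tau$ is an ordinary dyadic stopping time on $I_0$. Its stopping arcs, together with the arc $\T\setminus I_0$, form a family with $R=\{\tau=\infty\}$. This family satisfies \eqref{S1}, by the definition of $X_*$ and the second inequality in \eqref{stopped}. The first inequality in \eqref{stopped} gives $\log(1/\beta_k)\le2\log^-X_*$ on $\{\tau=k\}$. Thus
\[
\sum_k|\{\tau=k\}|\log(1/\beta_k)<\infty .
\]
Since $\eps\log(1/\eps)\le\eps\log(1/\beta)+\beta$, condition \eqref{S2} follows. We have found a Szeg\H{o} family, contrary to the hypothesis.

\smallskip
\emph{Step 2: a nonnegative martingale.} Take $L$ from Step 1, and let $\phi_k=\log(\Pi_{k-1}/X_k)$ for $n\le k\le L$. By \eqref{drift}, this is a martingale and
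\[
\sum_{k=n}^{L-1}\delta_k\rho_ke^{\phi_k}+\rho_Le^{\phi_L}=\sum_{k=n}^{L-1}(\Pi_{k-1}-\Pi_k)+\Pi_{L-1}=1 .
\]
Also $\phi_n\ge\Lambda$. Define $\chi_n=\Lambda$ and $\chi_{k+1}=\chi_k\phi_{k+1}^+/\E_k\phi_{k+1}^+$, with $0/0=0$. Since $\phi_k^+\le\E_k\phi_{k+1}^+$, induction shows that $(\chi_k)$ is a martingale with $0\le\chi_k\le\phi_k^+$. Therefore $e^{\chi_k}\le1+e^{\phi_k}$, and
\begin{equation}\label{chi}
\sum_{k=n}^{L-1}\delta_k\rho_ke^{\chi_k}+\rho_Le^{\chi_L}\le3 .
\end{equation}

\smallskip
\emph{Step 3: stopping.} Let $\sigma$ be the first $k\ge n$ such that $\rho_ke^{\chi_k/2}\le1$ or $k=L$, and put $\psi=\chi_\sigma$. The first and third assertions of \eqref{psi} follow at once. In the second, the terms with $k\le n$ contribute at most $e^\Lambda$. A nonnegative dyadic martingale can at most double in one step, so for $n<k\le\sigma$,
\[
\delta_ke^{\psi_k/4}\le\tfrac32\delta_{k-1}e^{\chi_{k-1}/2}\le\tfrac32\delta_{k-1}\rho_{k-1}e^{\chi_{k-1}} .
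\]
By \eqref{chi}, these terms contribute at most $9/2$.
\end{proof}

We now turn this martingale into an outer function.

\begin{lemma}\label{outer}
Assume the hypotheses of Lemma \ref{mart}, and let $2\le p<\infty$. There are functions $h_n\in H^\infty$, converging to $1$ locally uniformly in $\D$, such that
\[
\sup_n\sum_{k=1}^\infty\delta_k\cE_k(h_n)<\infty\qquad\text{and}\qquad\int_\T|h_n|^p\rho_\infty\,dm\le Ce^{-a\Lambda},
\]
where $a>0$ and $C$ are absolute constants.
\end{lemma}

\begin{proof}
For large $n$, take $\sigma$ and $\psi$ from Lemma \ref{mart} and define
\[
h(z)=h_n(z)=\exp\Big(\frac ap\int\frac{\zeta+z}{\zeta-z}\,(\psi(\zeta)-\Lambda)\,dm(\zeta)\Big).
\]
The function $\psi-\Lambda$ has $L^1$ norm at most $2\Lambda$, and it has mean zero on each arc of $\cD_n$. Hence $h_n\to1$ locally uniformly.

Write $\psi_I$ for the mean of $\psi$ on $I$. We choose the absolute constant $0<a\le1/8$ so small that
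\begin{equation}\label{hbound}
|h(z)|^p\le\exp\Big(\frac18\sum_{I'\in\cD_k}\kappa(I,I')\psi_{I'}\Big)\qquad(z\in r_kI,\ I\in\cD_k,\ k\ge1).
\end{equation}
On the boundary, \eqref{super} and \eqref{psi} give
\[
\int|h|^p\rho_\infty\,dm=e^{-a\Lambda}\int e^{a\psi}\rho_\infty\,dm\le Ce^{-a\Lambda}\int e^{a\psi}\rho_\sigma\,dm\le3Ce^{-a\Lambda}.
\]

It remains to estimate the two parts of $\cE_k(h)$. We use \eqref{hbound}, Jensen's inequality, the symmetry of $\kappa$ and both parts of \eqref{super} to get
\begin{align*}
\int(|h|^p\rho)(r_k\zeta)\,dm&\le C\int\rho_ke^{\psi_k/4}\,dm\\
&\le C\int_{\{\sigma\ge k\}}e^{\psi_k/4}\,dm+C\int_{\{\sigma<k\}}\rho_\sigma e^{\psi/4}\,dm .
\end{align*}
Multiplied by $\delta_k$ and summed over $k$, this is at most $C(e^\Lambda+8)$ by \eqref{psi}.

For the derivative, write $I\sim I'$ when $I,I'\in\cD_k$ lie in one stopping arc of generation less than $k$. In that case $\psi=\psi_I$ on $I'$. Let $\theta_I=\sum_{I'\not\sim I}\kappa(I,I')$. Let $M_I$ be the larger of $\psi_I$ and the $\kappa(I,\cdot)$-weighted mean of the numbers $\psi_{I'}$ with $I'\not\sim I$. Since $\int\zeta(\zeta-z)^{-2}\,dm=0$, we have for $z\in r_kI$
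\[
2^{-k}\Big|\frac{h'(z)}{h(z)}\Big|\le C\int|\psi-\psi_I|\,P(z,\cdot)\,dm\le C\sum_{I'\not\sim I}\kappa(I,I')(\psi_I+\psi_{I'})\le2C\theta_IM_I .
\]
By \eqref{hbound}, $|h(z)|^p\le e^{M_I/8}$. Using $\theta_I\le1$ and then Jensen's inequality,
\[
2^{-kp}|h'(z)|^p\le C_p\theta_Ie^{M_I/4}\le C_p\sum_{I'\not\sim I}\kappa(I,I')\big(e^{\psi_I/4}+e^{\psi_{I'}/4}\big).
\]
By symmetry, it follows that
\[
\int2^{-kp}|h'(r_k\zeta)|^p\,dm\le2C_p\sum_{I\in\cD_k}|I|\,\theta_Ie^{\psi_I/4}.
\]
The arcs on which $\sigma\ge k$ contribute at most $\int_{\{\sigma\ge k\}}e^{\psi_k/4}\,dm$ to the sum. Let $J$ be a stopping arc of generation $s<k$. If $I$ is the $i$th subarc from the nearer end of $J$, then $\theta_I\le C/i$. So the subarcs of $J$ contribute at most
\[
C(k-s)2^{-(k-s)}|J|\,e^{\psi_J/4}.
\]
Multiplying by $\delta_k\le(3/2)^{k-s}\delta_s$ and summing over $k>s$ gives at most $C\delta_s|J|e^{\psi_J/4}$. Altogether,
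\[
\sum_{k=1}^\infty\delta_k\int2^{-kp}|h'(r_k\zeta)|^p\,dm\le C_p\int\sum_{k\le\sigma}\delta_ke^{\psi_k/4}\,dm\le C_p(e^\Lambda+5).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (ii) implies (i). If (i) holds, expand $\bar z=\sum c_nz^n$. Then $1-\sum c_nz^{n+1}$ converges to zero, which gives (iii). Lemma \ref{unique} shows that (iii) implies (iv).

For the remaining implications, let $\mathcal X$ be the Banach space of formal power series that converge in $L^p(\mu)$, with the norm $\sup_N\|S_NF\|_{p,\mu}$. Let $\Sigma:\mathcal X\to L^p(\mu)$ assign to each series its sum.

\smallskip
\emph{(iv) implies (i).} Suppose that (iv) holds and $\Sigma$ is not onto. Then $\Sigma^*$ is not bounded below, so some unit vector $v\in L^{p'}(\mu)$ has $\|\Sigma^*v\|<1$. The map $F\mapsto(S_NF)_N$ embeds $\mathcal X$ isometrically in the space of convergent $L^p(\mu)$-valued sequences. By the Hahn--Banach theorem, there are $u_N,u_\infty\in L^{p'}(\mu)$, with norms summing to less than $1$, such that
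\[
\int(\Sigma F)\,v\,d\mu=\int(\Sigma F)\,u_\infty\,d\mu+\sum_{N=0}^\infty\int(S_NF)\,u_N\,d\mu\qquad(F\in\mathcal X).
\]
Thus $g=v-u_\infty$ is nonzero, and for every polynomial $Q$,
\begin{equation}\label{dual}
\int Qg\,d\mu=\sum_{N=0}^\infty\int(S_NQ)\,u_N\,d\mu .
\end{equation}
Replace $p$ by $\max(p,2)$, and let $q$ be the new conjugate exponent. We still have $g\in L^q(\mu)$, and the numbers $\eta_N=\|u_N\|_{q,\mu}$ are summable. We claim that these facts and \eqref{dual} force $\int g\,d\mu=0$.

For a power series $F$ whose partial sums are bounded in $L^p(\mu)$, define
\[
\Phi(F)=\sum_{N=0}^\infty\int(S_NF)\,u_N\,d\mu .
\]
By dominated convergence $\Phi(S_LF)\to\Phi(F)$, so \eqref{dual} gives
\begin{equation}\label{Phi}
|\Phi(F)|\le\|g\|_{q,\mu}\limsup_{L\to\infty}\|S_LF\|_{p,\mu}.
\end{equation}
Let $b_k=2^{-k}+\sum_{2^{k-1}\le N<2^k}\eta_N$, and let $\delta_k=c\sum_{j\ge k}(2/3)^{j-k}b_j$. For small $c>0$ this sequence satisfies \eqref{delta}, and $b_k\le\delta_k/c$.

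Fix $t\in(0,1]$ and $\Lambda>0$, and take $h_n$ from Lemma \ref{outer}. Each $h_n$ is bounded and has nontangential limits almost everywhere. Hence $\cE_k(h_n)\to\int|h_n|^p\rho_\infty\,dm$ as $k\to\infty$, by bounded convergence. Lemma \ref{partial} and \eqref{Phi} now give
\[
|\Phi(O_th_n)|\le C_p\|g\|_{q,\mu}\,t^{-1/p}e^{-a\Lambda/p}.
\]
By Lemma \ref{partial} and H\"older's inequality,
\[
\sum_{N\ge2^l}\eta_N\|S_N(O_th_n)\|_{p,\mu}\le Ct^{-1/p}\Big(\sum_{k>l}\delta_k\Big)^{1/q}\Big(\sum_{k\ge1}\delta_k\cE_k(h_n)\Big)^{1/p}.
\]
This tends to $0$ as $l\to\infty$, uniformly in $n$. Since $O_th_n\to O_t$ coefficientwise, we conclude that $\Phi(O_th_n)\to\Phi(O_t)$. As $\Lambda$ is arbitrary, $\Phi(O_t)=0$. Finally, $O_t\to1$ coefficientwise as $t\to0$, and the partial sums of the $O_t$ are uniformly bounded by Lemma \ref{partial}. Hence $\int g\,d\mu=\Phi(1)=0$, as claimed.

For each $j\ge0$, the identity \eqref{dual} remains true with $z^jg$ and $z^ju_{N+j}$ in place of $g$ and $u_N$. So $\int z^jg\,d\mu=0$ for all $j\ge0$. By the Riesz theorem, $\log|gw|$ is integrable. Now
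\[
\log|gw|=\frac1q\log(|g|^qw)+\frac1p\log w,
\]
and $|g|^qw\in L^1(m)$. Thus $\log^-w$ is integrable, and the empty family is a Szeg\H{o} family. This contradicts (iv).

\smallskip
\emph{(i) implies (ii).} We use a perturbation of bases, as in \cite{LT23}. By the open mapping theorem, each $f$ has a Fourier series with partial sums bounded by $C\|f\|_{p,\mu}$. Apply this to $\bar z^nf$, truncate, and multiply by $z^n$. We see that $f$ is a limit of polynomials with spectrum in $[n,\infty)$ and with partial sums bounded by $C\|f\|_{p,\mu}$, for any $n$ we wish.

Choose a normalized Schauder basis of $L^p(\mu)$. Approximate its elements by such polynomials $Q_j$, with the spectrum of each lying to the right of the preceding ones. If the approximations are close enough, $(Q_j)$ is an equivalent basis. Let $Q_j^*$ be its coefficient functionals, and write out the terms of $f=\sum_jQ_j^*(f)Q_j$ as one power series. A partial sum ending within the block of $Q_j$ differs from $\sum_{i<j}Q_i^*(f)Q_i$ by at most $C|Q_j^*(f)|$, which tends to zero if the basis is infinite. So the power series converges to $f$, and its coefficients are bounded linear functionals of $f$.
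\end{proof}

The Parseval identity of \cite{HW17} cannot be retained for a measure that is not singular. Indeed, a square-summable series converging to zero in $L^p(\mu)$ defines an $H^2$ function that vanishes on $\{w>0\}$, so it is trivial. In particular $\bar z$ then has no square-summable Fourier series.

Theorem \ref{main} also has a meaning in prediction theory, where the mean convergence of the series for the linear predictor is a classical problem \cite{Blo85}. The theorem settles the deterministic case.

\begin{corollary}
A stationary sequence $(\xi_n)_{n\in\mathbb Z}$ of unit vectors in a Hilbert space satisfies a norm-convergent equation $\xi_0=\sum_{n=1}^\infty a_n\xi_{-n}$ if and only if its spectral measure has no Szeg\H{o} family.
\end{corollary}

\begin{proof}
Identify $\xi_{-n}$ with $z^n$ in $L^2(\mu)$, where $\mu$ is the spectral measure or its reflection. The equation is then statement (iii), after division by the first nonzero term. Reflection does not affect (iv).
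\end{proof}

\subsection{The Role of the Singular Part}
We say that $\mu$ \emph{has Fourier series} if it satisfies the conditions of Theorem \ref{main}. In Szeg\H{o}'s theorem the singular part is irrelevant. Here no condition on $w$ alone can be sufficient, other than $w=0$.

\begin{corollary}\label{sing}
A probability measure $\mu$ is singular if and only if $(\mu+\nu)/2$ has Fourier series for every discrete probability measure $\nu$.
\end{corollary}

\begin{proof}
If $\mu$ is singular, then so is $(\mu+\nu)/2$. Otherwise, choose a compact set $R$ of positive measure on which $w$ is bounded below. Let $G_k$ be the union of the arcs of $\cD_k$ that miss $R$. Choose $1\le k_1<k_2<\cdots$ with $|\T\setminus(R\cup G_{k_j})|\le2^{-j}$.

Let $\cI$ consist of the arcs of $\cD_{k_j}$ contained in $G_{k_j}\setminus G_{k_{j-1}}$, for $j\ge1$, where $G_{k_0}=\varnothing$. Then $\eps_{k_j}\le2^{1-j}$, and all other $\eps_k$ vanish. Let $\nu=\sum_j2^{-j}\nu_j$, where $\nu_j$ is uniformly distributed on the centers of the arcs of $\cD_{k_j}$. We have $P\nu(z_I)\ge c2^{-j}$ for $I\in\cD_{k_j}$. So $\cI$ is a Szeg\H{o} family for $(\mu+\nu)/2$.
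\end{proof}

\subsection{Cantor Sets of Positive Measure}
Let $0<\alpha_n\le1/2$ with $\sum\alpha_n<\infty$. Start with a closed half circle $A_0$. Obtain $A_n$ by removing from each arc of $A_{n-1}$ its open middle part of relative length $\alpha_n$. We call the removed arcs the \emph{gaps of step $n$}. The set $A_n$ consists of $2^n$ arcs of length $\ell_n\asymp2^{-n}$, and $A=\bigcap A_n$ has positive measure.

\begin{corollary}\label{cantor}
If $\sum\alpha_n\log(1/\alpha_n)=\infty$, then every probability measure carried by $A$ has Fourier series. If the sum is finite, then normalized Lebesgue measure on $A$ does not have Fourier series.
\end{corollary}

\begin{proof}
Let the sum be finite, and let $\mu$ be normalized Lebesgue measure on $A$. The gaps and $\T\setminus A_0$ form a Szeg\H{o} family. Indeed, each gap $J$ adjoins an arc of comparable length in which $A$ has density bounded below, so $P\mu(z_J)\ge c$. The gaps of step $n$ have total length comparable to $\alpha_n$, so \eqref{S2} follows from the subadditivity of $x\log(1/x)$.

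Conversely, let $\mu$ be carried by $A$ and have a Szeg\H{o} family $\cI$. We must show that the sum is finite. Note that $R\subset A$ up to a null set. Put $\beta_k=\sum_j\eps_j2^{-|k-j|/2}$. This sequence is positive and summable, and $\eps_k\le\beta_k\le1$. For an arc $I$ of generation $k$, let $\Gamma(I)=\log(1/\beta_k)$. Then
\begin{equation}\label{Gamma}
\sum_{I\in\cI}|I|\Gamma(I)<\infty,\qquad|\Gamma(I)-\Gamma(J)|\le1+\frac12\Big|\log\frac{|I|}{|J|}\Big|\quad\text{for any arcs }I,J.
\end{equation}
Call a gap of step $n$ \emph{visible} if it meets no $I\in\cI$ with $|I|\ge\ell_n$. We claim that the sum of $|J|\Gamma(J)$ over the visible gaps $J$ is finite.

Suppose first that $J$ meets some $I\in\cI$ with $|I|\ge|J|/4$. Then $|J|\Gamma(J)\le C|I|(1+\Gamma(I))$. Each $I$ meets at most one visible gap, because gaps of steps $n\le n'$ are at distance at least $\ell_{n'}$ from each other. So these gaps contribute a finite sum.

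For any other visible gap $J$, almost every point of the middle quarter of $J$ lies in some $I\in\cI$ at distance at least $|J|/8$ from $\T\setminus J$. Since $\mu(J)=0$, we have $P\mu(z_I)\le C(|I|/|J|)P\mu(z_J)$. By \eqref{Gamma},
\[
\Gamma(J)\le C+\Gamma(I)+\log^-P\mu(z_I)+\log^+P\mu(z_J).
\]
Integrate over the middle quarter of $J$ and sum over $J$. The second and third terms give finite sums by \eqref{Gamma} and \eqref{S1}. So does the last, because $P\mu(z_J)$ is bounded on $J$ by a multiple of the Hardy--Littlewood maximal function of $\mu$, which is in weak $L^1$. This proves the claim.

At least $c2^n$ arcs of $A_{n-1}$ meet $R$. If the middle gap of such an arc is not visible, then the arc contains an endpoint of some $I\in\cI$ with $|I|\ge\ell_n$. There are only $o(2^n)$ such $I$, since $\sum|I|<\infty$. Hence for large $n$ a fixed proportion of the gaps of step $n$ are visible. If $J_n$ denotes a gap of step $n$, it follows that $\sum\alpha_n\Gamma(J_n)<\infty$.

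By \eqref{Gamma}, $\Gamma(J_n)\ge\log(1/\beta_n)-\frac12\log(1/\alpha_n)-C$. If $\beta_n\le\alpha_n^{3/4}$, this gives $\log(1/\alpha_n)\le4\Gamma(J_n)+4C$. Otherwise $\alpha_n\log(1/\alpha_n)\le C\alpha_n^{3/4}\le C\beta_n$. Summing the two cases shows that $\sum\alpha_n\log(1/\alpha_n)<\infty$.
\end{proof}

For example, let $\alpha_n=1/(n\log^sn)$ for large $n$, with $s>1$. Lebesgue measure on $A$ has Fourier series exactly when $s\le2$. In that range, so does every measure of mixed type on $A$.

\section{Bi-Infinite Fourier Series}

A sequence $(g_n)$ in $L^2(\mu)$ is \emph{Bessel} if $\sum|\langle f,g_n\rangle|^2\le B\|f\|_{2,\mu}^2$ for some $B$ and all $f$. Let $E=\{w>0\}$. Berner \cite{Ber24} showed that a bi-infinite expansion with Bessel coefficient functionals forces $w$ to be bounded below on $E$. He also constructed such expansions when $w$ is bounded above and below on $E$ and the two parts of $\mu$ lie in disjoint closed arcs. We now give the exact condition.

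\begin{theorem}\label{two}
For a Borel probability measure $\mu$ on $\T$, the following are equivalent.
\begin{enumerate}
\item[(a)] There is a Bessel sequence $(g_n)_{n\in\mathbb Z}$ such that, for every $f\in L^2(\mu)$, the sums $\sum_{n=-M}^N\langle f,g_n\rangle z^n$ converge to $f$ in norm as $M,N\to\infty$ independently.
\item[(b)] There are constants $c,C>0$ such that $w\ge c$ almost everywhere on $E$ and
\begin{equation}\label{twoweight}
\int_E|K(f\mu)|^2\,\frac{dm}w\le C\int|f|^2\,d\mu\qquad(f\in L^2(\mu)).
\end{equation}
\end{enumerate}
If $\mu$ has no atoms, the equivalence remains true when convergence in \textup{(a)} is required only for $M=N$.
\end{theorem}

In \eqref{twoweight}, $K(f\mu)$ denotes the nontangential boundary values. This is a two-weight inequality for the Hilbert transform, and such inequalities have been characterized in real-variable terms \cite{LSSU14,Lac14}. For singular $\mu$, condition (b) is vacuous.

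\begin{proof}
Let $\cH\subset L^2(\mu)$ be the subspace of functions that vanish $\mu_s$-almost everywhere. We regard its elements as functions on $E$, extended by zero and defined $m$-almost everywhere. For $F\in L^2(m)$, let $S_{M,N}F=\sum_{n=-M}^N\widehat F(n)z^n$. For $f\in L^2(\mu)$,
\begin{equation}\label{adj}
\int(S_{M,N}F)\,\bar f\,d\mu=\int F\,\overline{D_{M,N}f}\,dm,
\end{equation}
where
\[
D_{M,N}f=\sum_{n=-M}^N\widehat{f\mu}(n)z^n=\bar z^MK(\zeta^Mf\mu)-z^{N+1}K(\bar\zeta^{N+1}f\mu).
\]

\smallskip
\emph{(a) implies (b).} The formula $Tf=\sum\langle f,g_n\rangle z^n$ defines a bounded operator from $L^2(\mu)$ to $L^2(m)$. Passing to almost everywhere convergent subsequences shows that $Tf=f$ almost everywhere on $E$. Thus $\int_E|f|^2\,dm\le B\int_E|f|^2w\,dm$ for $f\in\cH$. It follows that $w\ge1/B$ on $E$, and that $\cH\subset L^2(m)$.

For $\phi\in\cH$ put $T_n\phi=\bar z^nT(z^n\phi)$. Let $T_\infty$ be a weak operator limit of a subsequence of the averages $L^{-1}\sum_{n<L}T_n$. Then $T_\infty$ commutes with multiplication by $z$ and $\bar z$. Approximating $1_E$ by its Fej\'er means, we get $T_\infty\phi=1_ET_\infty\phi$. Since $T_\infty\phi=\phi$ on $E$, we have $T_\infty\phi=\phi$.

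By the uniform boundedness principle, the operators $S_{0,N}T$ are uniformly bounded on $L^2(\mu)$. For $n>M$,
\[
S_{M,M}T_n\phi=\bar z^n(S_{0,n+M}-S_{0,n-M-1})T(z^n\phi).
\]
Averaging over $n$ and passing to the limit gives
\begin{equation}\label{SM}
\|S_{M,M}\phi\|_{2,\mu}\le C\|\phi\|_{2,\mu}\qquad(\phi\in\cH,\ M\ge0).
\end{equation}

Suppose instead that $\mu$ has no atoms and only the symmetric sums are known to converge. Then the operators $S_{N,N}T$ are uniformly bounded, and we use
\[
S_{M,M}T_n\phi+\bar z^{2n}Q_n=\bar z^n(S_{n+M,n+M}-S_{n-M-1,n-M-1})T(z^n\phi).
\]
Here $Q_n$ is a trigonometric polynomial of degree at most $M$ whose coefficients are bounded in $n$. By Wiener's lemma, the averages of $\bar z^{2n}Q_n$ tend weakly to zero in $L^2(\mu)$. So \eqref{SM} holds again.

Replace $\phi$ by $\bar z^M\phi$ in \eqref{SM} and use \eqref{adj}. We obtain $\int_E|D_{0,N}f|^2w^{-1}\,dm\le C\|f\|_{2,\mu}^2$ for even $N$, and hence for all $N$, because $w\ge1/B$ on $E$. The functions $K(f\mu)(r\zeta)$ are convex combinations of the $D_{0,N}f$. Fatou's lemma now gives \eqref{twoweight}.

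\smallskip
\emph{(b) implies (a).} Write $O=1/K\mu$ and $V=V_\mu$. Since $V$ is a contraction into $H^2$, \eqref{adj} gives
\begin{equation}\label{Oh}
\|S_{M,N}(Oh)\|_{2,\mu}\le2\|h\|_2\qquad(h\in L^2(m)).
\end{equation}
We have $V\bar z=(1-O)/z$, and $1-|1-O|^2=|O|^2w$ almost everywhere. Applying \eqref{kacz} to $\bar z$, we find
\[
\|S_NO\|_{2,\mu}^2\longrightarrow1-\|1-O\|_2^2=\int|O|^2w\,dm .
\]
Also $S_NO\to O$ in $L^2(m)$. Fatou's lemma and the convergence of the norms show that $S_NO$ converges in $L^2(\mu)$ to $1_EO\in\cH$. By linearity, \eqref{Oh} and density,
\begin{equation}\label{conv}
S_{M,N}(Oh)\to1_EOh\in\cH\quad\text{in }L^2(\mu)\qquad(h\in L^2(m)).
\end{equation}

By (b), $\cH$ is boundedly contained in $L^2(m)$. By \eqref{adj} and \eqref{twoweight}, the operators $S_{M,N}$ are uniformly bounded from $\cH$ to $L^2(\mu)$. The functions $\phi\in\cH$ with $\phi/O\in L^2(m)$ are dense in $\cH$. So \eqref{conv} implies that $S_{M,N}\phi\to\phi$ in $L^2(\mu)$ for every $\phi\in\cH$.

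If $f$ is a trigonometric polynomial, then $Vf=f+OQ$ for some trigonometric polynomial $Q$. By \eqref{conv}, $S_NVf$ converges in $L^2(\mu)$ to a function $\tilde f$ with $f-\tilde f\in\cH$. By \eqref{kacz} and density, this is true for every $f\in L^2(\mu)$, and $\|f-\tilde f\|_{2,\mu}\le\|f\|_{2,\mu}$. Therefore
\[
Tf=Vf+(f-\tilde f)
\]
defines a bounded operator from $L^2(\mu)$ to $L^2(m)$, and $S_{M,N}Tf\to\tilde f+(f-\tilde f)=f$ in $L^2(\mu)$. The sequence $g_n=T^*z^n$ satisfies (a).
\end{proof}

\begin{remark*}
The hypothesis on atoms cannot be dropped from the last assertion. Let $E$ be the open upper half circle, and let $\mu$ be $1_Em$ plus a mass $1/2$ at the point $1$. Then \eqref{twoweight} fails for $f=1$. Now extend $f|_E$ to the lower half circle by $F(\zeta)=2f(1)-f(\bar\zeta)$. Every symmetric partial sum of $F$ takes the value $f(1)$ at the point $1$, so these sums converge to $f$ in $L^2(\mu)$.
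\end{remark*}

\end{document}
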